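\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\X}{\mathbf{X}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\Log}{\operatorname{Log}}

\title{Rough Differential Equations and Uniqueness of Signature beyond the H\"older Scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
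The universal limit theorem for rough differential equations and the uniqueness theorem for the signature are known for paths of finite $p$-variation, $p<\infty$. We determine how far beyond this range they remain true. For rough paths with modulus of continuity $|\log h|^{-\gamma}$, equations with Gevrey vector fields of order $\sigma\ge1$ are well posed if and only if $\gamma>\sigma$, and the signature determines the path up to tree-like equivalence if and only if $\gamma>1$. Every path with such a modulus can be lifted to a rough path. The main ingredient is the coproduct argument of Boedihardjo and Geng for composing controlled paths with nonlinear maps, which we carry out with an order of expansion that tends to infinity.
\end{abstract}

\section{Introduction}

Controlled differential equations
\begin{equation}
\dd Y_t=f(Y_t)\,\dd X_t,\quad Y_0=y,\label{eq:RDE}
\end{equation}
describe the response of a nonlinear system to a multidimensional signal $X$. They include stochastic differential equations and the affine systems of control theory. If the vector fields commute, the solution depends continuously on $X$ in the uniform norm, so that (\ref{eq:RDE}) makes sense for every continuous signal (cf. Sussmann \cite{Sus78}). Without commutativity this is false, and one has to ask how irregular the signal may be.

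Lyons \cite{Lyo98} solved (\ref{eq:RDE}) for signals of finite $p$-variation, where $p<\infty$ is arbitrary. The signal has to be given together with its iterated integrals
\[
X^n_{s,t}=\int_{s<u_1<\cdots<u_n<t}\dd X_{u_1}\otimes\cdots\otimes\dd X_{u_n}
\]
of orders $n\le p$. These determine all higher orders, and the series $\X_{0,1}=(1,X^1_{0,1},X^2_{0,1},\ldots)$ is called the \textit{signature}. Two theorems lie at the base of the resulting theory. The \textit{universal limit theorem} states that $Y$ is a continuous function of $\X$. The \textit{uniqueness theorem}, due to Hambly--Lyons \cite{HL10} for $p=1$ and to Boedihardjo--Geng--Lyons--Yang \cite{BGLY16} for all finite $p$, states that the signature determines the path up to tree-like equivalence.

In Gubinelli's approach \cite{Gub04}, the solution is a \textit{controlled path}, whose increments have a local expansion in the tensors $X^n_{s,t}$. Boedihardjo and Geng \cite{BG20} developed this approach in Banach spaces for every positive H\"older exponent (cf. also \cite{BDFT20} in finite dimensions). Their key step is the stability of such expansions under nonlinear maps. Taylor's formula produces products of iterated integrals, and the coproduct $\delta_k$ turns these products back into linear expressions in $\X_{s,t}$.

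All general versions of the two theorems that we know of require finite $p$-variation, which amounts to H\"older continuity after a time change. This leaves out signals with a logarithmic modulus of continuity, such as the Gaussian processes of Mocioalca--Viens \cite{MV05}. The problem of going further has a natural formulation. By Lyons' extension theorem, H\"older rough paths of all exponents are the H\"older paths in a single metric group $G$, which was used in \cite{BGLY16}. It consists of the group-like series $a$ for which $\|a\|=\sup_n|a^n|^{1/n}$ is finite. For which moduli $\omega$ do the two theorems hold under the sole assumption $\|\X_{s,t}\|\le\omega(t-s)$?

We answer this question for both theorems. Suppose that $f$ is of Gevrey order $\sigma\ge1$, the case $\sigma=1$ being the analytic one. Then (\ref{eq:RDE}) has a unique solution, which is a Lipschitz function of $\X$, as soon as
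\begin{equation}
\lim_{h\to0}\omega(h)\log^{\sigma}(1/h)=0\label{eq:CondRDE}
\end{equation}
(Theorem \ref{thm:RDE}). For moduli of logarithmic type this condition is also necessary (Theorem \ref{thm:Sharp}). The uniqueness theorem holds if and only if
\begin{equation}
\liminf_{h\to0}\omega(h)\log(1/h)=0\label{eq:CondSig}
\end{equation}
(Theorem \ref{thm:Sig}). These results apply to every signal of the stated regularity, because each path with a logarithmic modulus has a lift to $G$ with the same modulus up to a constant (Theorem \ref{thm:Lift}).

The difficulty is that no expansion of fixed order has a remainder $o(h)$ on intervals of length $h$. We therefore expand to an order $N$ comparable to $\log(1/h)$. The algebraic argument of \cite{BG20} is valid at every order, and the task is to control its error as $N\to\infty$. For increments of size $\eps$ we obtain an error of order $(C\eps N^\sigma)^N$, which explains (\ref{eq:CondRDE}). The same linearization of products, applied to polynomials of large degree in the signature, shows that a simple closed curve in $G$ cannot be covered by fewer than $e^{c/\eps}$ balls of small radius $\eps$. This explains (\ref{eq:CondSig}).

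Several other ideas are borrowed. Truncating a divergent expansion at a scale-dependent order is classical in averaging theory and backward error analysis (cf. \cite{Nei84,BG94}). The passage from Euler approximations to a flow follows Davie \cite{Dav08} and Bailleul \cite{Bai15}. Rough paths that produce a drift along an iterated Lie bracket appear in Friz--Oberhauser \cite{FO09}. Lifts of H\"older paths were constructed by Lyons--Victoir \cite{LV07} one level at a time, whereas we use an iteration of Nash--Moser type that treats all levels together. Detecting loops of the signature path by one-forms or winding numbers is the strategy of \cite{BGLY16}, Le Donne--Z\"ust \cite{LZ21} and Schachermayer--Teichmann--Tissot-Daguette \cite{STT26}. The last two works concern paths of bounded variation.

\vspace{2mm}\noindent\textbf{Organization.} Section 2 introduces rough paths with a general modulus. In Section 3, we construct such paths and approximate them by classical ones. Section 4 contains the composition estimate. Differential equations are treated in Section 5, and the uniqueness of signature in Section 6.

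\section{Preliminary notions}

\subsection{Group-like tensor series}

Let $U$ and $V$ be real Banach spaces. The tensor powers $V^{\otimes n}$ are completed under the projective norm, so that bounded multilinear maps on $V$ extend to them with the same norm. We write $T((V))$ for the algebra of series $a=(a^0,a^1,\ldots)$ with $a^n\in V^{\otimes n}$. Its unit is $\one$, and its product is written $a\otimes b$ or $ab$.

We follow the notation of \cite{BG20}. The symbol $\boxtimes$ denotes the graded projective tensor product of copies of $T((V))$. The coproduct $\delta_k$ is the algebra homomorphism given by
\begin{equation}
\delta_k(v_1\otimes\cdots\otimes v_n)\triangleq\sum_{(I_1,\ldots,I_k)}v_{I_1}\boxtimes\cdots\boxtimes v_{I_k}.\label{eq:Coproduct}
\end{equation}
The sum runs over ordered partitions of $\{1,\ldots,n\}$ into possibly empty sets, and $v_I$ is the product of the $v_i$, $i\in I$, in increasing order. A series $a$ is \textit{group-like} if $a^0=1$ and
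\begin{equation}
\delta_k(a^n)=\sum_{n_1+\cdots+n_k=n}a^{n_1}\boxtimes\cdots\boxtimes a^{n_k}\qquad\text{for all }k,n.\label{eq:GroupLike}
\end{equation}
A series $\ell$ is a \textit{Lie series} if $\delta_2\ell=\ell\boxtimes\one+\one\boxtimes\ell$.

We use the following standard consequences (cf. \cite{Reu93}, Chapters 1 and 3). Group-like series form a group, and the $n$-th level of $a^{-1}$ is $(-1)^n$ times the reversal of $a^n$. The exponential is a bijection from Lie series onto group-like series. Truncations of Lie series are Lie series. A $C^1$ path $a_t$ starting at $\one$ is group-like if and only if $a_t^{-1}\dot a_t$ is a Lie series for all $t$.

Set
\[
\|a\|\triangleq\sup_{n\ge1}|a^n|^{1/n},\qquad G\triangleq\{a\text{ group-like}:\|a\|<\infty\}.
\]
On $G$ we have $\|ab\|\le\|a\|+\|b\|$ and $\|a^{-1}\|=\|a\|$. Thus $d(a,b)\triangleq\|a^{-1}b\|$ is a left invariant metric, for which each level $a\mapsto a^n$ is continuous.

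We also need the submultiplicative norms $|a|_\lambda\triangleq\sum_{n\ge0}\lambda^n|a^n|$, $\lambda>0$. If $a^0=1$, then
\begin{equation}
\|a\|\le\lambda^{-1}|a|_\lambda,\qquad\text{and}\qquad|a-\one|_\lambda\le\tfrac12\quad\text{when }\lambda\|a\|\le\tfrac13.\label{eq:Norms}
\end{equation}
Let $\pi_n$ be the projection onto the levels at most $n$, where $n$ need not be an integer. For $R\ge1$ and any series $a$,
\begin{equation}
|\pi_na|_{R\lambda}\le R^n|a|_\lambda,\qquad|a-\pi_na|_\lambda\le R^{-n}|a|_{R\lambda}.\label{eq:Trunc}
\end{equation}

\subsection{Rough paths with a general modulus}

A \textit{modulus} is a continuous nondecreasing function $\omega:[0,1]\to[0,\infty)$ that vanishes exactly at $0$. We call it \textit{logarithmic} if $\omega(h)\le B\omega(h^2)$ for some $B\ge2$ and all $h$. The main example is $\omega(h)=\log^{-\gamma}(e/h)$ with $\gamma>0$. With $\kappa\triangleq\log_2B$, iteration gives
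\begin{equation}
\omega(h)\le Bq^\kappa\omega(h^q)\qquad\text{for all }q\ge1.\label{eq:Doubling}
\end{equation}
In particular, a logarithmic modulus is bounded below by a multiple of $\log^{-\kappa}(e/h)$.

\begin{defn}
An \textit{$\omega$-rough path} is a path $\X:[0,1]\to G$ with $\X_0=\one$ whose increments $\X_{s,t}\triangleq\X_s^{-1}\X_t=(1,X^1_{s,t},X^2_{s,t},\ldots)$ satisfy
\[
|X^n_{s,t}|\le\omega(t-s)^n\qquad\text{for all }n\ge1\text{ and }s\le t.
\]
The set of these paths is denoted by $\Omega_\omega$. The \textit{signature} of $\X$ is $\X_1$.
\end{defn}

We equip $\Omega_\omega$ with the metric
\[
\rho_\omega(\X,\tilde\X)\triangleq\sup_{n\ge1}\sup_{s<t}\frac{|X^n_{s,t}-\tilde X^n_{s,t}|}{\omega(t-s)^n}.
\]
A sequence of paths converges \textit{levelwise} if each level converges uniformly on $[0,1]$.

If $\omega(h)=Kh^\beta$ for some $K,\beta>0$, we speak of a \textit{H\"older rough path}. This agrees with the usual notion of a weakly geometric H\"older rough path. Indeed, by Lyons' extension theorem (\cite{Lyo98}, Theorem 2.2.1), a $\beta$-H\"older multiplicative functional of order $[1/\beta]$ has a unique extension whose $n$-th level is $O(|t-s|^{n\beta})$ for each $n$. It satisfies
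\begin{equation}
|X^n_{s,t}|\le\frac{(K'(t-s))^{n\beta}}{\Gamma(1+n\beta)},\label{eq:Lyons}
\end{equation}
where $K'$ depends only on $\beta$ and the H\"older norm. The extension is group-like if the original functional is weakly geometric (cf. \cite{CDLL16}). The \textit{canonical lift} of a Lipschitz path in $V$ is the H\"older rough path formed by its iterated integrals.

\vspace{2mm}\noindent\textbf{Notation.} The letters $c$ and $C$ denote positive constants that may change from line to line. They never depend on an order of truncation.

\section{Construction and approximation of rough paths}

In this section $\omega$ is a logarithmic modulus. We first show that $\omega$-rough paths exist above every path of the corresponding regularity.

Multiplying a lift of $x$ on the right by $e^{z_t}$ gives a lift of $x+z$. However, this creates velocity components of all degrees, and their effect on short intervals is too large. We remove those of high degree at each step.

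\begin{thm}\label{thm:Lift}
There is a constant $C$, depending only on $B$, with the following property. If $x:[0,1]\to V$ satisfies $|x(t)-x(s)|\le\omega(t-s)$ for $s\le t$, then there is $\X\in\Omega_{C\omega}$ with $X^1_{s,t}=x(t)-x(s)$. Moreover, $\X_t$ depends only on $x|_{[0,t]}$.
\end{thm}

\begin{proof}
Let $h_0\triangleq1/e$, and let $h_{k+1}$ be the smallest $h$ with $\omega(h)=\omega(h_k)/B$. Then $h_{k+1}\le h_k^2$. The numbers $\lambda_k\triangleq1/\omega(h_k)$ and $n_k\triangleq\log(1/h_k)$ satisfy
\[
\lambda_{k+1}=B\lambda_k,\qquad n_0=1,\qquad n_{k+1}\ge2n_k.
\]
Extend $x$ by $x(0)$ to negative times, and set
\[
x_k(t)\triangleq\frac1{h_k}\int_{t-h_k}^tx(u)\,\dd u,\qquad z_k\triangleq x_{k+1}-x_k.
\]
Then $x_k\to x$ uniformly, $|z_k|\le2/\lambda_k$ and $|\dot z_k|\le2e^{n_{k+1}}/\lambda_k$. Define continuous paths of Lie series by $v_0\triangleq\dot x_0$ and
\[
\hat v_k\triangleq e^{-z_k}v_ke^{z_k}+e^{-z_k}\frac{\dd}{\dd t}e^{z_k},\qquad v_{k+1}\triangleq\pi_{n_{k+1}}\hat v_k.
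\]
The first level of $v_k$ is $\dot x_k$, and its degree is at most $n_k$.

\textit{Bounds on the velocities.} Let $\alpha_k\triangleq\sup_t|v_k(t)|_{\lambda_k}$. By (\ref{eq:Trunc}), for every $R\ge1$,
\begin{equation}
|\hat v_k|_{R\lambda_k}\le e^{4R}\big(R^{n_k}\alpha_k+2Re^{n_{k+1}}\big).\label{eq:Velocity}
\end{equation}
We claim that $\alpha_k\le e^{\Lambda n_k}$ if $\Lambda\ge1$ is large enough in terms of $B$. This is clear for $k=0$. If it holds for $k$, then (\ref{eq:Velocity}) with $R=B$ gives
\[
\alpha_{k+1}\le e^{4B}\big((Be^\Lambda)^{n_{k+1}/2}+2Be^{n_{k+1}}\big)\le e^{\Lambda n_{k+1}},
\]
since $n_{k+1}\ge2$. Next we take $R=e^{\Lambda+2}$ in (\ref{eq:Velocity}) and use (\ref{eq:Trunc}) to obtain
\[
\eta_k\triangleq\sup_t|\hat v_k-v_{k+1}|_{\lambda_k}\le e^{4R}\big((e^\Lambda/R)^{n_{k+1}/2}+2R(e/R)^{n_{k+1}}\big)\le Ce^{-n_{k+1}}.
\]
We can therefore fix $h_*\in(0,h_0^\Lambda]$, depending only on $B$, such that $e^{10}h_*\sum_k\eta_k\le1$.

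\textit{Convergence.} Let $\X[j]$ solve $\dot\X[j]=\X[j]v_j$ with $\X[j]_0=\one$. The increments
\[
\hat\X[j]_{s,t}\triangleq e^{-z_j(s)}\X[j]_{s,t}e^{z_j(t)}
\]
solve the same equation with velocity $\hat v_j$. Hence
\begin{equation}
\X[j+1]_{s,t}=\hat\X[j]_{s,t}+\int_s^t\X[j+1]_{s,u}\,(v_{j+1}-\hat v_j)(u)\,\hat\X[j]_{u,t}\,\dd u.\label{eq:Duhamel}
\end{equation}
Let $I$ be an interval of length $h\le h_*$, and let $k$ be the largest index with $h\le h_k^\Lambda$. For $j\ge k$, let $m_j$ and $\hat m_j$ be the suprema of $|\X[j]_{s,t}|_{\lambda_k}$ and $|\hat\X[j]_{s,t}|_{\lambda_k}$ over $s\le t$ in $I$. By (\ref{eq:Duhamel}) and Gronwall's lemma,
\[
m_k\le e^{h\alpha_k}\le e,\qquad\hat m_j\le\exp(4B^{k-j})m_j,\qquad m_{j+1}\le\hat m_j\exp(\hat m_jh\eta_j).
\]
Since $\sum_{j\ge k}4B^{k-j}\le8$, induction gives $\hat m_j\le e^{10}$ and
\[
\log m_j\le1+\sum_{k\le i<j}(4B^{k-i}+e^{10}h\eta_i)\le10.
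\]
It now follows from (\ref{eq:Duhamel}) that $|\X[j+1]_{s,t}-\X[j]_{s,t}|_{\lambda_k}\le C(B^{k-j}+\eta_j)$ on $I$. The increments thus converge on every interval of length at most $h_*$, and by multiplicativity on all intervals.

The limit $\X$ is group-like, has the required first level, and depends only on the past of $x$. By (\ref{eq:Norms}), (\ref{eq:Doubling}) and the maximality of $k$, for $s\le t$ in $I$ we have
\[
\|\X_{s,t}\|\le e^{10}\omega(h_k)=e^{10}B\omega(h_{k+1})\le e^{10}B^2\Lambda^\kappa\omega(h).
\]
Longer intervals are divided into at most $1+1/h_*$ intervals of length at most $h_*$.
\end{proof}

\begin{rem}
Let $x$ be a centred Gaussian process in $\mathbb R^d$ with $\mathbb E|x(t)-x(s)|^2\le C\log^{-2\gamma-1}(e/|t-s|)$, where $\gamma>0$. By the classical entropy bound, it has a version whose modulus is a random multiple of $\log^{-\gamma}(e/h)$, so Theorem \ref{thm:Lift} applies. As in \cite{LV07}, the lift is not unique and we do not claim that it is canonical.
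\end{rem}

The next result shows that $\omega$-rough paths are limits of classical objects.

\begin{prop}\label{prop:Approx}
(i) Every $\X\in\Omega_\omega$ is a levelwise limit of H\"older rough paths in $\Omega_{C\omega}$, where $C$ depends only on $B$.\\
(ii) Let $\dim V<\infty$. Every H\"older rough path in $\Omega_\omega$ is a levelwise limit of canonical lifts of Lipschitz paths, which belong to $\Omega_{2\omega}$ and satisfy a common H\"older bound.
\end{prop}

\begin{proof}
(i) Let $m\ge2$, $h\triangleq1/m$, $t_i\triangleq ih$ and $N\triangleq\lceil3\log(e/h)\rceil$. Write $\lambda(u)\triangleq1/(3e\omega(u))$ and $\lambda\triangleq\lambda(h)$. By (\ref{eq:Norms}) we have $|\log\X_{t_i,t_{i+1}}|_{e\lambda}\le1$. According to (\ref{eq:Trunc}), the Lie polynomial $\ell_i\triangleq\pi_N\log\X_{t_i,t_{i+1}}$ satisfies
\[
|\ell_i|_\lambda\le1,\qquad e^{\ell_i}=\X_{t_i,t_{i+1}}+E_i,\qquad|E_i|_\lambda\le e^{1-N}\le eh^3.
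\]
Define $\mathbf Z$ by $\mathbf Z_0=\one$ and $\mathbf Z_{t_i,t}\triangleq\exp((t-t_i)\ell_i/h)$ for $t\in[t_i,t_{i+1}]$.

For $i<j$, expand $\mathbf Z_{t_i,t_j}$ as a product of the factors $\X_{t_l,t_{l+1}}+E_l$. A term with $k$ error factors contains at most $k+1$ blocks of consecutive increments of $\X$. Each block is itself an increment, so its $|\cdot|_{\lambda(t_j-t_i)}$-norm is at most $2$. Therefore
\begin{equation}
|\mathbf Z_{t_i,t_j}-\X_{t_i,t_j}|_{\lambda(t_j-t_i)}\le2\big((1+2eh^3)^m-1\big)\le Ch^2.\label{eq:Grid}
\end{equation}
In particular, $\|\mathbf Z_{t_i,t_j}\|\le C\omega(t_j-t_i)$.

Now let $t_i\le s<t\le t_{i+1}$ and write $t-s=h^q$ with $q\ge1$. With $R\triangleq h^{-(q-1)/N}$, we have $|h^{q-1}\ell_i|_{R\lambda}\le1$ by (\ref{eq:Trunc}). Hence
\[
\|\mathbf Z_{s,t}\|\le\frac e{R\lambda}=3e^2\omega(h)\Big(\frac{t-s}h\Big)^{1/N}.
\]
Thus $\mathbf Z$ is H\"older. Since $h^{1/N}\le e^{-1/10}$, the inequality (\ref{eq:Doubling}) bounds the right hand side by $Cq^\kappa e^{-q/10}\omega(t-s)\le C\omega(t-s)$. The triangle inequality gives $\mathbf Z\in\Omega_{C\omega}$. Levelwise convergence as $m\to\infty$ follows from (\ref{eq:Grid}) and equicontinuity.

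(ii) Suppose that $\X$ is $1/n$-H\"older for an integer $n$. Geodesic approximation (cf. \cite{FV10}, Chapter 8) provides Lipschitz paths whose lifts of order $n$ converge uniformly to $\pi_n\X$, with bounded $1/n$-H\"older norms. Their canonical lifts $\X[j]$ satisfy (\ref{eq:Lyons}) with a common constant. By the Arzel\`a--Ascoli theorem and the uniqueness of the extension, they converge levelwise to $\X$.

Since $h^{1/n}=o(\omega(h))$, there is $h_*>0$ such that $\|\X[j]_{s,t}\|\le\omega(t-s)$ whenever $t-s\le h_*$. By (\ref{eq:Lyons}), there is $l_*$ such that $|X[j]^l_{s,t}|\le\omega(h_*)^l$ for all $j,s,t$ and all $l>l_*$. For $t-s\ge h_*$ and $l\le l_*$, uniform convergence gives $|X[j]^l_{s,t}|\le(2\omega(t-s))^l$ once $j$ is large.
\end{proof}

\section{Stability of expansions under Gevrey transforms}

Fix $\sigma\ge1$. A smooth map $f:U\to\mathcal L(V;U)$ belongs to the \textit{Gevrey class} $\mathcal G^\sigma$ if there is $A\ge1$ such that
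\[
\|D^kf\|_\infty\le A^{k+1}(k!)^\sigma\qquad\text{for all }k\ge0.
\]
In this section $f$ is such a map, and all constants depend only on $A$ and $\sigma$.

For $v\in V$ and a smooth Banach space valued map $g$ on $U$, set $f_vg(y)\triangleq Dg(y)(f(y)v)$. Define linear maps on $V^{\otimes n}$ by
\[
(f^ng)(y)(v_1\otimes\cdots\otimes v_n)\triangleq f_{v_1}\cdots f_{v_n}g(y),\qquad F_n\triangleq f^n\id.
\]
Formally, a solution of (\ref{eq:RDE}) is a controlled path with the infinitely many derivative paths $F_n(Y_t)$. The series $\sum_nF_n(Y_s)X^n_{s,t}$ diverges in general, so we have to work with its truncations.

\subsection{The algebraic identity and the growth of coefficients}

The first lemma is the composition argument of \cite{BG20}, Section 4, in the form that we need.

\begin{lem}\label{lem:Alg}
Let $a\in G$, $y\in U$ and $N\ge1$, and let $g$ be smooth. As $\lambda\to0$,
\[
g\Big(y+\sum_{n=1}^N\lambda^nF_n(y)a^n\Big)=\sum_{n=0}^N\lambda^n(f^ng)(y)a^n+O(\lambda^{N+1}).
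\]
\end{lem}

\begin{proof}
Let $1\le n\le N$. By Taylor's formula and (\ref{eq:GroupLike}), the coefficient of $\lambda^n$ on the left hand side is
\[
\sum_{k=1}^n\frac1{k!}D^kg(y)\Big(\sum_{\substack{n_1+\cdots+n_k=n\\ n_i\ge1}}\big(F_{n_1}(y)\boxtimes\cdots\boxtimes F_{n_k}(y)\big)\delta_k(a^n)\Big).
\]
Here $F_j(y)$ is extended by zero to levels other than $j$. This is a bounded linear function of $a^n$. By (\ref{eq:Coproduct}), its value at $v_1\otimes\cdots\otimes v_n$ is
\[
\sum_{\{I_1,\ldots,I_k\}}D^kg(y)\big(F_{|I_1|}(y)v_{I_1},\ldots,F_{|I_k|}(y)v_{I_k}\big),
\]
summed over unordered partitions of $\{1,\ldots,n\}$ into nonempty sets. This equals $f_{v_1}\cdots f_{v_n}g(y)$ by induction on $n$. Indeed, when $f_{v_1}$ is applied to the formula for $f_{v_2}\cdots f_{v_n}g$, it either differentiates $D^kg$ and creates the block $\{1\}$, or differentiates one argument and adds $1$ to its block.
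\end{proof}

\begin{lem}\label{lem:Growth}
With $C_1\triangleq2^{\sigma+2}A^2$, we have $\|D^jF_n\|_\infty\le C_1^{n+j}(n!\,j!)^\sigma$ for all $n\ge1$ and $j\ge0$.
\end{lem}

\begin{proof}
By the Leibniz rule, $D^jF_n$ evaluated at unit vectors is a sum of contractions of $n$ derivatives $D^{k_1}f,\ldots,D^{k_n}f$ with $\sum_ik_i=n-1+j$. The index set of this sum does not depend on $f$ or on the spaces. Each term has norm at most
\[
A^{2n+j}\big((n+j)!\big)^{\sigma-1}\prod_ik_i!.
\]
The sum of the products $\prod_ik_i!$ is the value of $D^jF_n(0)$ for the scalar vector field $1/(1-y)$. In that case $F_n(y)=(2n-3)!!\,(1-y)^{1-2n}$, so this value is
\[
(2n-3)!!\;j!\binom{2n-2+j}j\le2^{3n+j}n!\,j!.
\]
We conclude by using $(n+j)!\le2^{n+j}n!\,j!$.
\end{proof}

\subsection{A composition estimate that is uniform in the order}

To compare two drivers, we add a parameter to the state space. Fix $\rho>0$ and set
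\[
Z\triangleq U\times[0,\rho],\qquad Z_0\triangleq U\times\{0,\rho\}.
\]
Products carry the maximum norm. For a map on $Z$, we let $\|\cdot\|_{C^2}$ be the maximum of the uniform norms of the map and its first two derivatives. We let $\|\cdot\|_\Lip$ be the maximum of the uniform norm and the Lipschitz constant \textit{on $Z_0$}.

A \textit{segment of size $\eps$} is an affine map $\theta\mapsto a_\theta$ from $[0,\rho]$ to $T((V))$ such that $a_0,a_\rho\in G$ and
\[
|a^n_\theta|\le\eps^n,\qquad|\partial_\theta a^n_\theta|\le\eps^n\qquad\text{for all }n\ge1.
\]
Its \textit{Euler map} of order $N\ge0$ is
\[
\mu^N_a:Z\to Z,\qquad\mu^N_a(y,\theta)\triangleq\Big(y+\sum_{n=1}^NF_n(y)a^n_\theta,\ \theta\Big).
\]

\begin{thm}\label{thm:Comp}
There are constants $c_0,C>0$ such that the following holds whenever $N\ge1$ and $\eps N^\sigma\le c_0$.\\
(i) {[}Truncation{]} If $a$ is a segment of size $\eps$ and $0\le M\le N$, then
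\[
\|\mu^N_a-\mu^M_a\|_{C^2}\le C\eps e^{-M}.
\]
(ii) {[}Composition{]} If $a,b,w$ are segments of size $\eps$ with $w_\theta=a_\theta b_\theta$ for $\theta\in\{0,\rho\}$, then
\[
\|\mu^N_b\circ\mu^N_a-\mu^N_w\|_\Lip\le CNe^{-N}.
\]
\end{thm}

\begin{proof}
Set $K\triangleq1+16C_1$ and $c_0\triangleq(4e3^\sigma C_1K)^{-1}$. We repeatedly use that $n!\le N^{n-1}$ for $1\le n\le N$.

(i) By Lemma \ref{lem:Growth}, the $C^2$-norm of $F_n(y)a^n_\theta$ is at most
\[
C(C_1\eps)^n(n!)^\sigma\le C\eps(C_1\eps N^\sigma)^{n-1}\le C\eps e^{-n}.
\]
It remains to sum over $M<n\le N$.

(ii) We treat the dilation parameter as one more variable. Set
\[
\Phi_a(y,\theta,\lambda)\triangleq\Big(y+\sum_{n=1}^N\lambda^nF_n(y)\,\eps^{-n}a^n_\theta,\ \theta,\ \lambda\Big),
\]
so that $\mu^N_a$ corresponds to $\lambda=\eps$. For a smooth map $\Phi$ and $r>0$, define
\[
[\Phi]_r\triangleq\sup_{Z\times[0,r]}\ \sum_{k=1}^{N+2}\frac{r^k}{k!}|D^k\Phi|.
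\]
By the Leibniz rule, the same sum with the term $k=0$ included is submultiplicative. Let $r\le r_N\triangleq(4C_1(N+2)^\sigma)^{-1}$. The $n$-th term of $\Phi_a$ is a product of three factors, so its contribution to $[\Phi_a]_r$ is at most
\[
(2r)^n\cdot C_1^n(n!)^\sigma\sum_{j=0}^{N+2}(C_1r)^j(j!)^{\sigma-1}\cdot(1+r)\le4(2C_1r)^n(n!)^\sigma\le8C_1r\,2^{1-n}.
\]
The identity contributes $r$. Therefore
\begin{equation}
[\Phi_a]_r\le Kr\qquad\text{for all }r\le r_N,\label{eq:Majorant}
\end{equation}
and the same holds for $b$ and $w$.

From now on let $r\triangleq r_N/K$. Our choice of $c_0$ ensures that $\eps\le r/e$. By Fa\`a di Bruno's formula and (\ref{eq:Majorant}),
\[
[\Phi_b\circ\Phi_a]_r\le\sup_{Z\times[0,r]}\sum_{k=1}^{N+2}\frac{[\Phi_a]_r^k}{k!}|D^k\Phi_b|\le[\Phi_b]_{Kr}\le K^2r.
\]
Consequently, $\Delta\triangleq\Phi_b\circ\Phi_a-\Phi_w$ satisfies
\begin{equation}
|D^k\Delta|\le2K^2k!\,r^{1-k}\quad\text{on }Z\times[0,r],\qquad1\le k\le N+2.\label{eq:DeltaBound}
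\end{equation}

So far no algebra has been used. Let $\theta\in\{0,\rho\}$, so that $a_\theta$ is group-like. We apply Lemma \ref{lem:Alg} to each of the maps $g=F_m(\cdot)b^m_\theta$, $0\le m\le N$. For these maps
\[
(f^ng)(y)a^n_\theta=F_{n+m}(y)(a^n_\theta\otimes b^m_\theta).
\]
Since $w_\theta=a_\theta b_\theta$, it follows that $\Delta(z,\lambda)=O(\lambda^{N+1})$ for every $z\in Z_0$. Taylor's formula then gives
\[
\Delta(z,\eps)=\int_0^\eps\frac{(\eps-\lambda)^N}{N!}\,\partial_\lambda^{N+1}\Delta(z,\lambda)\,\dd\lambda,\qquad z\in Z_0.
\]
The right hand side is defined on the whole convex set $Z$. By (\ref{eq:DeltaBound}), both its uniform norm and its Lipschitz constant there are at most $2K^2(N+2)(\eps/r)^{N+1}$. As $\eps/r\le1/e$, the result follows.
\end{proof}

\section{Rough differential equations}

Throughout this section, $f\in\mathcal G^\sigma$ and
\[
N(h)\triangleq\lceil3\log(e/h)\rceil,\qquad\text{so that }e^{-N(h)}\le h^3.
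\]

\subsection{Existence, uniqueness and continuity}

\begin{defn}\label{def:Sol}
Let $\X\in\Omega_\omega$. A continuous path $Y:[0,1]\to U$ is a \textit{solution} of (\ref{eq:RDE}) if $Y_0=y$ and
\[
Y_t-Y_s=\sum_{n=1}^{N(t-s)}F_n(Y_s)X^n_{s,t}+o(t-s),
\]
uniformly as $t-s\downarrow0$.
\end{defn}

\begin{rem}\label{rem:Consistent}
Suppose that $\X$ is $\beta$-H\"older and put $h=t-s$. By Lemma \ref{lem:Growth}, the terms with $n>1/\beta$ add up to $O\big((h^\beta N(h)^\sigma)^{[1/\beta]+1}\big)=o(h)$. Definition \ref{def:Sol} then reduces to Davie's formulation of the usual notion of solution (cf. \cite{Dav08,FV10}). For the canonical lift of a Lipschitz path it gives the solution of the ordinary differential equation.
\end{rem}

\begin{thm}\label{thm:RDE}
There is $c_*>0$, depending only on $A$ and $\sigma$, such that the following holds for every modulus with
\[
\limsup_{h\to0}\omega(h)\log^\sigma(1/h)<c_*.
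\]
(i) {[}Existence and uniqueness{]} For every $\X\in\Omega_\omega$ and $y\in U$, the equation (\ref{eq:RDE}) has exactly one solution.\\
(ii) {[}Continuity estimate{]} There is $M=M(A,\sigma,\omega)$ such that the solutions driven by $\X,\tilde\X\in\Omega_\omega$ and started at $y,\tilde y$ satisfy
\[
\sup_{0\le t\le1}|Y_t-\tilde Y_t|\le M\big(|y-\tilde y|+\rho_\omega(\X,\tilde\X)\big).
\]
(iii) {[}Universal limit theorem{]} If a sequence in $\Omega_\omega$ converges levelwise to $\X$, then the corresponding solutions started at $y$ converge uniformly to $Y$.

In particular, under (\ref{eq:CondRDE}) these conclusions hold for every $f\in\mathcal G^\sigma$ and every constant multiple of $\omega$.
\end{thm}

We take $c_*\triangleq3^{-\sigma}c_0$, so that $\omega(h)N(h)^\sigma\le c_0$ for all small $h$. Fix $\X,\tilde\X\in\Omega_\omega$ and any $\rho>\rho_\omega(\X,\tilde\X)$. The segment $a(s,t)$ joining $\X_{s,t}$ to $\tilde\X_{s,t}$ has size $\omega(t-s)$. Define
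\[
\mu_{s,t}\triangleq\mu^{N(t-s)}_{a(s,t)},\qquad\mu_{s,s}\triangleq\id,\qquad\mu_{\mathcal P}\triangleq\mu_{t_{m-1},t_m}\circ\cdots\circ\mu_{t_0,t_1},
\]
where $\mathcal P=\{t_0<\cdots<t_m\}$ is a partition. The proof of the theorem rests on the following local estimate.

\begin{lem}\label{lem:Sewing}
There is $\tau>0$, depending only on $A,\sigma,\omega$, such that for $t-s\le\tau$ and every partition $\mathcal P$ of $[s,t]$,
\begin{equation}
\|\mu_{\mathcal P}-\mu_{s,t}\|_\Lip\le7(t-s)^2.\label{eq:Sewing}
\end{equation}
Moreover, $\mu_{\mathcal P}$ is $2$-Lipschitz on $Z_0$.
\end{lem}

\begin{proof}
Set $\eta\triangleq1/20$. We begin with a perturbation inequality. Let $\mu_1,\mu_2:Z\to Z$ preserve $\theta$ and satisfy $\|\mu_i-\id\|_{C^2}\le\eta$. Let $R_1,R_2:Z_0\to U$ satisfy $\|R_i\|_\Lip\le\eta$. Then
\begin{equation}
\|(\mu_2+R_2)\circ(\mu_1+R_1)-\mu_2\circ\mu_1\|_\Lip\le(1+3\eta)\big(\|R_1\|_\Lip+\|R_2\|_\Lip\big).\label{eq:Perturb}
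\end{equation}
Indeed, the difference equals
\[
R_2\circ(\mu_1+R_1)+\int_0^1D\mu_2(\mu_1+\xi R_1)R_1\,\dd\xi.
\]
The first term has norm at most $(1+2\eta)\|R_2\|_\Lip$. The second has norm at most $(1+\eta+\eta(1+2\eta))\|R_1\|_\Lip$.

Let $s<u<t$, $h\triangleq t-s\le\tau$ and $N\triangleq N(h)$. If $\tau$ is small, Theorem \ref{thm:Comp} applies at every scale not exceeding $\tau$, and all Euler maps below are within $\eta$ of the identity in $C^2$. By Part (i) of that theorem at the scales $u-s$ and $t-u$, the maps $\mu_{s,u}$ and $\mu_{u,t}$ differ from $\mu^N_{a(s,u)}$ and $\mu^N_{a(u,t)}$ by at most $Ce^{-N}$. Part (ii) with $\eps=\omega(h)$, together with (\ref{eq:Perturb}), gives
\begin{equation}
\|\mu_{u,t}\circ\mu_{s,u}-\mu_{s,t}\|_\Lip\le CN(h)h^3\le h^2\label{eq:Defect}
\end{equation}
for small $\tau$. We also require $7\tau^2\le\eta$.

We prove (\ref{eq:Sewing}) by induction on the number of intervals in $\mathcal P$, the case of one interval being trivial. Choose an interval $[u,u']$ of $\mathcal P$ that contains the midpoint of $[s,t]$. The restrictions $\mathcal P'$ and $\mathcal P''$ of $\mathcal P$ to $[s,u]$ and $[u',t]$ have fewer intervals, and each spans a length at most $h/2$. By the induction hypothesis, (\ref{eq:Perturb}) and (\ref{eq:Defect}),
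\[
\|\mu_{u,u'}\circ\mu_{\mathcal P'}-\mu_{s,u'}\|_\Lip\le1.15\cdot\tfrac74h^2+h^2\le3.1h^2.
\]
Composing with $\mu_{\mathcal P''}$ and using the same inequalities again, we obtain
\[
\|\mu_{\mathcal P}-\mu_{s,t}\|_\Lip\le1.15\big(3.1+\tfrac74\big)h^2+h^2\le7h^2.
\]
Finally, the Lipschitz constant of $\mu_{\mathcal P}$ is at most $1+2\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:RDE}]
\textit{Existence.} Let $t-s\le\tau$, and let $\mathcal P'$ refine a partition $\mathcal P$ of $[s,t]$. We replace the factors of $\mu_{\mathcal P}$ by their refinements one at a time. Lemma \ref{lem:Sewing} gives
\begin{equation}
\sup_{Z_0}|\mu_{\mathcal P'}-\mu_{\mathcal P}|\le14\sum_i(t_{i+1}-t_i)^2\le14|\mathcal P|,\label{eq:Cauchy}
\end{equation}
where $|\mathcal P|$ is the mesh. Hence $\mu_{\mathcal P}$ converges uniformly on $Z_0$ to a $2$-Lipschitz map $\psi_{s,t}$ as $|\mathcal P|\to0$. We have
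\[
\psi_{u,t}\circ\psi_{s,u}=\psi_{s,t},\qquad|\psi_{s,t}-\mu_{s,t}|\le7(t-s)^2.
\]
The first identity extends $\psi$ to all $s\le t$. Define $Y$ and $\tilde Y$ by $(Y_t,0)=\psi_{0,t}(y,0)$ and $(\tilde Y_t,\rho)=\psi_{0,t}(\tilde y,\rho)$. For $t-s\le\tau$,
\begin{equation}
|Y_t-Y_s|\le C\omega(t-s)+7(t-s)^2,\label{eq:Equi}
\end{equation}
and likewise for $\tilde Y$. Both paths are therefore continuous, and they are solutions.

\textit{Uniqueness.} Let $Y'$ be any solution driven by $\X$, and let $\mathcal P$ be a partition of $[s,t]$ with $t-s\le\tau$. By telescoping,
\[
|(Y'_t,0)-\mu_{\mathcal P}(Y'_s,0)|\le2\sum_i|(Y'_{t_{i+1}},0)-\mu_{t_i,t_{i+1}}(Y'_{t_i},0)|.
\]
The right hand side tends to zero with $|\mathcal P|$. Thus $(Y'_t,0)=\psi_{s,t}(Y'_s,0)$, and $Y'=Y$.

\textit{Continuity.} The map $\psi_{0,t}$ is Lipschitz with constant $M\triangleq2^{\lceil1/\tau\rceil}$. This gives $|Y_t-\tilde Y_t|\le M\max(|y-\tilde y|,\rho)$, and Part (ii) follows by letting $\rho\downarrow\rho_\omega(\X,\tilde\X)$.

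For Part (iii), note that for fixed $\mathcal P$ the point $\mu_{\mathcal P}(y,0)$ is a continuous function of $y$ and finitely many tensors $X^n_{t_i,t_{i+1}}$. The bound (\ref{eq:Cauchy}) is uniform over $\Omega_\omega$. We thus obtain pointwise convergence of the solutions, successively on intervals of length $\tau$. By (\ref{eq:Equi}), the convergence is uniform.
\end{proof}

\begin{rem}
Let $\dim V<\infty$, and let $\omega$ be a logarithmic modulus satisfying (\ref{eq:CondRDE}). By Proposition \ref{prop:Approx}, every $\X\in\Omega_\omega$ is a levelwise limit of canonical lifts in $\Omega_{C\omega}$. By Part (iii), the classical solutions converge to $Y$ along every such sequence. The solution is therefore determined by ordinary calculus, and does not depend on our choice of $N(h)$.
\end{rem}

\subsection{Necessity of the condition}

When (\ref{eq:CondRDE}) fails, the classical solution map is already discontinuous on $\Omega_\omega$. No other definition of solution can then restore the universal limit theorem.

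\begin{thm}\label{thm:Sharp}
Let $\dim V\ge2$, and let $\omega$ be a logarithmic modulus that does not satisfy (\ref{eq:CondRDE}). Then there are $f\in\mathcal G^\sigma$ on $U=\mathbb R^2$ and a sequence of Lipschitz paths with the following properties. Their canonical lifts belong to $\Omega_\omega$ and converge levelwise to the constant path, while the solutions started at $0$ satisfy $|Y_1|\to\infty$.
\end{thm}

\begin{proof}
We work in the plane spanned by two independent unit vectors $e_1,e_2\in V$. By assumption and monotonicity, $\omega(e^{-n})\ge cn^{-\sigma}$ for infinitely many integers $n$. For these $n$ we claim that
\begin{equation}
\omega(h)\ge c_1n^{-\sigma}h^{1/n}\qquad\text{for all }h\in(0,1],\label{eq:LowerMod}
\end{equation}
with $c_1>0$ independent of $n$. For $h\ge e^{-n}$ this follows from monotonicity. For $h=e^{-qn}$ with $q\ge1$, it follows from (\ref{eq:Doubling}) and the boundedness of $q^\kappa e^{-q}$.

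Let $\ell_n\triangleq[e_1,[e_1,\ldots,[e_1,e_2]]]$ have degree $n$, so that $|\ell_n|\le2^n$. Set
\[
\gamma_n\triangleq\tfrac14c_1n^{-\sigma},\qquad\X[n]_t\triangleq\exp(t\gamma_n^n\ell_n).
\]
Then $\|\X[n]_{s,t}\|\le2\gamma_n(t-s)^{1/n}$. By (\ref{eq:LowerMod}), $\X[n]$ is a H\"older rough path in $\Omega_{\omega/2}$. Its levels $1,\ldots,n-1$ vanish, so $\X[n]$ converges levelwise to the constant path.

For $L>0$, define
\[
\varphi(u)\triangleq\int_0^\infty e^{-\xi}\cos\big(L\xi^\sigma u+\tfrac\pi4\big)\,\dd\xi.
\]
Then $\|\varphi^{(k)}\|_\infty\le L^k\Gamma(\sigma k+1)=\sqrt2\,|\varphi^{(k)}(0)|$. Choose $e_1^*,e_2^*\in V^*$ biorthogonal to $e_1,e_2$, and set
\[
f(y_1,y_2)v\triangleq\big(e_1^*(v),\ \varphi(y_1)e_2^*(v)\big).
\]
By Stirling's formula $f\in\mathcal G^\sigma$. Moreover, $F_n(y)\ell_n=(0,\varphi^{(n-1)}(y_1))$. In view of Remark \ref{rem:Consistent}, the solution driven by $\X[n]$ and started at $0$ is
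\[
Y[n]_t=\big(0,\ t\gamma_n^n\varphi^{(n-1)}(0)\big).
\]
Stirling's formula gives $|Y[n]_1|^{1/n}\to\frac14c_1L(\sigma/e)^\sigma$. We choose $L$ so that this limit exceeds $1$.

Finally, for each $n$ we approximate $\X[n]$ by canonical lifts in $\Omega_\omega$, using Proposition \ref{prop:Approx} (ii). The corresponding solutions converge to $Y[n]$ by Theorem \ref{thm:RDE} (iii), applied with their common H\"older modulus. A diagonal sequence has the required properties.
\end{proof}

\begin{rem}
Every logarithmic modulus violates (\ref{eq:CondRDE}) for $\sigma=\kappa$. Boundedness of all derivatives of $f$, with no restriction on their growth, is therefore never sufficient for such a modulus.
\end{rem}

\section{Uniqueness of signature}

In this section we assume that $V$ has the approximation property. This covers finite dimensional spaces and Hilbert spaces. It is used only to ensure that the functionals $\phi_1\otimes\cdots\otimes\phi_n$, $\phi_i\in V^*$, separate the points of $V^{\otimes n}$ (cf. \cite{Rya02}, Chapter 4).

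\subsection{Polynomial approximation of logarithms}

Let $\mathcal A$ be the complex linear span of the above functionals, of all degrees $n\ge0$, regarded as linear forms on $T((V))$. It is a commutative graded algebra under the shuffle product
\[
PQ\triangleq(P\boxtimes Q)\circ\delta_2.
\]
By (\ref{eq:GroupLike}), we have $(PQ)(a)=P(a)Q(a)$ for $a\in G$. Thus a polynomial in the coordinates of a group-like series is again a linear form, as in Lemma \ref{lem:Alg}. Let $P^*$ be obtained from $P$ by conjugating the coefficients. By the Stone--Weierstrass theorem, $\mathcal A$ is dense in $C(K;\mathbb C)$ for every compact $K\subseteq G$.

For $v\in V$, define $D_vP(w)\triangleq P(w\otimes v)$. Since $\delta_2$ is a homomorphism, $D_v$ is a derivation of $\mathcal A$. Given $Q,g\in\mathcal A$, there is $P\in\mathcal A$ such that
\begin{equation}
D_vP=Q\,D_vg\quad\text{for all }v,\qquad\deg P\le\deg Q+\deg g.\label{eq:Primitive}
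\end{equation}
To see this, write $D_vg$ as a finite sum $\sum_i\phi_i(v)g_i$ with $\deg g_i<\deg g$, and take $P=\sum_i(Qg_i)\otimes\phi_i$.

A function $g$ without zeros on $K$ need not have a continuous logarithm there. The next lemma shows that the increments of the logarithm are nevertheless exponentially close to those of a single-valued function. We write $\Log$ for the principal branch.

\begin{lem}\label{lem:Log}
Let $K\subseteq G$ be compact, and let $g\in\mathcal A$ satisfy $\frac14\le|g|\le\frac34$ on $K$. There are $c,C>0$, $\vartheta\in(0,1)$ and $P_k\in\mathcal A$, $k\ge1$, with the following property. If $a,a'\in K$ and $d(a,a')\le c/k$, then $|g(a')/g(a)-1|\le\frac12$ and
\[
\Big|P_k(a')-P_k(a)-\Log\frac{g(a')}{g(a)}\Big|\le C\vartheta^k.
\]
\end{lem}

\begin{proof}
Let $p\ge1$ bound the degree of $g$. For $a\in K$, unit vectors $v_1,\ldots,v_n$ and $P\in\mathcal A$, the expression
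\[
P[t]\triangleq P(ae^{t_1v_1}\cdots e^{t_nv_n})
\]
is a polynomial in $t\in\mathbb R^n$, which we extend to $\mathbb C^n$. The map $P\mapsto P[t]$ is multiplicative for real $t$, and hence for complex $t$. Note that
\begin{equation}
P(a\otimes v_1\otimes\cdots\otimes v_n)=\partial_{t_1}\cdots\partial_{t_n}P[0].\label{eq:Derivs}
\end{equation}

The numbers $g(a\otimes w_1\otimes\cdots\otimes w_j)$ are bounded over all $a\in K$, all $j$ and all unit vectors $w_i$. Expanding the exponentials, we see that if $\sum_i|t_i|\le r\le1$, then
\[
|g[t]-g(a)|+|g^*[t]-\overline{g(a)}|\le Cr,\qquad|D_vg[t]|\le C|v|.
\]
Here $C$ is independent of $a$, $n$ and the $v_i$. With $\vartheta\triangleq31/32$, we can therefore fix $r$ such that
\begin{equation}
|1-g[t]g^*[t]|\le\vartheta,\qquad|1-g[t]/g(a)|\le\tfrac12\qquad\text{whenever }\sum_i|t_i|\le r.\label{eq:Complex}
\end{equation}

Let $P_k$ be given by (\ref{eq:Primitive}) with $Q\triangleq g^*\sum_{j=0}^{k-1}(1-gg^*)^j$. It does not depend on $a$, and its degree is at most $2kp$. Now fix $a\in K$ and set
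\[
L\triangleq-\sum_{j=1}^k\frac1j\Big(1-\frac g{g(a)}\Big)^j,\qquad R\triangleq P_k-L.
\]
Summing two geometric series, we obtain the following identity in $\mathcal A$:
\[
g\,D_vR=\Big(\big(1-g/g(a)\big)^k-(1-gg^*)^k\Big)D_vg.
\]
By (\ref{eq:Complex}), we have $|g[t]|\ge1/8$ and hence $|D_vR[t]|\le C\vartheta^k|v|$ when $\sum_i|t_i|\le r$. We apply (\ref{eq:Derivs}) to $D_{v_n}R$ and $v_1,\ldots,v_{n-1}$. Cauchy's inequality on the polydisc of radius $r/n$ yields
\[
|R(a\otimes v_1\otimes\cdots\otimes v_n)|\le C\vartheta^k(n/r)^{n-1}\qquad\text{for all }n\ge1.
\]

Write $a'=aw$ with $\|w\|\le c/k$, where $c\le r/(4p)$. Since $R$ has degree at most $2kp$ and the tensor norms are projective,
\[
|R(a')-R(a)|\le\sum_{n=1}^{2kp}|R(a\otimes w^n)|\le C\vartheta^k\sum_{n=1}^{2kp}(n/r)^{n-1}\|w\|^n\le C\vartheta^k.
\]
By uniform continuity, we may decrease $c$ so that $|g(a')/g(a)-1|\le\frac12$. Then $L(a')$ differs from $\Log(g(a')/g(a))$ by at most $2^{-k}$. As $L(a)=0$, the result follows.
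\end{proof}

\subsection{Simple closed curves and tree-like paths}

For a compact set $K\subseteq G$, let $\mathcal N(K,\eps)$ be the least number of closed balls of radius $\eps$, centred in $K$, that cover $K$.

\begin{thm}\label{thm:Entropy}
If $K\subseteq G$ is homeomorphic to a circle, then
\[
\liminf_{\eps\to0}\ \eps\log\mathcal N(K,\eps)>0.
\]
\end{thm}

\begin{proof}
Choose $g\in\mathcal A$ within distance $1/4$ of a homeomorphism from $K$ onto the circle $\{|z|=1/2\}$. Then Lemma \ref{lem:Log} applies, and $g$ winds once around the origin along $K$. Let $\eps$ be small and $k\triangleq[c/(3\eps)]$.

By a \textit{cycle} we mean a sequence $a_0,\ldots,a_m=a_0$ in $K$ with $d(a_j,a_{j+1})\le3\eps$. Its \textit{index} is the integer
\[
\frac1{2\pi i}\sum_{j=0}^{m-1}\Log\frac{g(a_{j+1})}{g(a_j)}.
\]
The increments of $P_k$ along a cycle add up to zero. By Lemma \ref{lem:Log}, a cycle of nonzero index with $m$ steps therefore satisfies
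\begin{equation}
2\pi\le Cm\vartheta^k.\label{eq:LongCycle}
\end{equation}

A sufficiently fine subdivision of $K$ is a cycle $(a_j)$ of index $\pm1$ with steps at most $\eps$. Let $S\subseteq K$ be the set of centres of an optimal cover. Choose $b_j\in S$ with $d(a_j,b_j)\le\eps$ and $b_m=b_0$. Then $(b_j)$ is a cycle with the same index. Indeed, each of the four logarithms around the quadrilateral $a_j,a_{j+1},b_{j+1},b_j$ has imaginary part at most $\pi/6$ in absolute value, so that their sum vanishes.

Now take a shortest cycle of nonzero index with points in $S$. It has no repeated point other than its endpoint. Otherwise it would split into two shorter cycles, one of which has nonzero index. Hence it has at most $\mathcal N(K,\eps)$ steps, and (\ref{eq:LongCycle}) gives $\log\mathcal N(K,\eps)\ge k\log(1/\vartheta)-C$.
\end{proof}

A \textit{real tree} is a geodesic metric space in which any two points are joined by a unique arc. Following \cite{BGLY16}, a path is \textit{tree-like} if it is the image of a closed continuous path in a real tree under a continuous map. Two paths in $G$ starting at $\one$ are \textit{tree-like equivalent} if they have the same endpoint, and the first followed by the reversal of the second is tree-like.

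\begin{thm}\label{thm:Sig}
Let $\omega$ be any modulus.\\
(i) {[}Uniqueness{]} Suppose that (\ref{eq:CondSig}) holds. Then the image of every path in $\Omega_\omega$ is homeomorphic to a real tree. Two paths in $\Omega_\omega$ with the same signature are tree-like equivalent. If both are injective, they agree up to reparametrization.\\
(ii) {[}Necessity{]} Suppose that (\ref{eq:CondSig}) fails and $\dim V\ge2$. Then $\Omega_\omega$ contains a path with signature $\one$ that is not tree-like.
\end{thm}

\begin{proof}
(i) Let $K$ be the union of the images of two paths in $\Omega_\omega$. It is a continuous image of an interval, and $\mathcal N(K,\omega(h))\le4/h$. Any compact $K'\subseteq K$ then satisfies $\mathcal N(K',2\omega(h))\le4/h$. By (\ref{eq:CondSig}) and Theorem \ref{thm:Entropy}, $K$ contains no simple closed curve. Consequently, two points of $K$ are joined by at most one arc.

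By the theorem of Bing and Moise (cf. \cite{Bin49}), a metric space that is a continuous image of a compact interval has a geodesic metric inducing its topology. Under such a metric $K$ is a real tree. Taking the two paths equal gives the first assertion. If the signatures agree, the first path followed by the reversal of the second is a closed path in this tree. If both paths are injective, they parametrize the unique arc from $\one$ to the common signature.

(ii) In this case $\omega(h)\ge c/\log(e/h)$ on $(0,1]$. Let $x:[0,1]\to V$ be an $R$-Lipschitz simple closed curve with $x_0=x_1=0$, and set $\X_t\triangleq e^{x_t}$. We have
\[
\X_{s,t}=\one+\int_0^1e^{-\xi x_s}(x_t-x_s)e^{\xi x_t}\,\dd\xi.
\]
Put $h=t-s$. Since $|x|\le R$ and $\log^n(e/h)\le n!\,e/h$, we obtain
\[
|X^n_{s,t}|\le\frac{h(2R)^n}{n!}\le\Big(\frac{2eR}{\log(e/h)}\Big)^n.
\]
Thus $\X\in\Omega_\omega$ if $R$ is small, and $\X_1=\one$. The path $\X$ is injective on $[0,1)$. If it were tree-like, the underlying closed path in the tree would also be injective on $[0,1)$, which is impossible.
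\end{proof}

Combining the two parts of the article, we find that a path with trivial signature has no effect on the equations that it drives.

\begin{cor}
Suppose that (\ref{eq:CondRDE}) holds and $f\in\mathcal G^\sigma$. If $\X\in\Omega_\omega$ and $\X_1=\one$, then every solution of (\ref{eq:RDE}) satisfies $Y_1=Y_0$.
\end{cor}

\begin{proof}
We use the notation of Section 5 with $\tilde\X=\X$ and omit $\theta$. By Theorem \ref{thm:Sig}, the image of $\X$ is a tree. Let $m$ be large. The points $\X_{j/m}$ span a finite subtree, whose vertices we take to be these points and the branch points. There are at most $2m$ vertices.

During $[j/m,(j+1)/m]$, the first visits of $\X$ to the vertices between $\X_{j/m}$ and $\X_{(j+1)/m}$ occur in their natural order. Adding these times to the grid gives a partition $\mathcal P$ with at most $2m^2$ intervals. Along $\mathcal P$ the path performs a closed walk on the finite tree, each step of which follows an edge or stays in place.

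Let $N\triangleq N(1/m)$, and orient each edge. If an edge has increment $a$, then $\|a\|\le\omega(1/m)$, and $\mu^N_a$ is a bijection of $U$ by Theorem \ref{thm:Comp} (i). Assign $\mu^N_a$ to the edge and its inverse to the reversed edge. The composition of these maps along a closed walk on a tree is the identity.

By both parts of Theorem \ref{thm:Comp}, each of these maps differs from the corresponding factor of $\mu_{\mathcal P}$ by at most $CNe^{-N}\le CNm^{-3}$. By Lemma \ref{lem:Sewing}, compositions of consecutive factors of $\mu_{\mathcal P}$ have Lipschitz constants bounded independently of $m$. Telescoping gives $\sup|\mu_{\mathcal P}-\id|\le CN/m$. Letting $m\to\infty$, we conclude that $\psi_{0,1}=\id$.
\end{proof}

\begin{rem}
A continuous path of finite $p$-variation in $G$ has covering numbers $O(\eps^{-p})$. Theorem \ref{thm:Entropy} therefore contains, for the spaces considered here, the implication from trivial signature to tree-like in \cite{HL10,BGLY16}. Its proof uses no rough integration. The example in Theorem \ref{thm:Sig} (ii) shows that the rate $1/\eps$ is optimal.
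\end{rem}

\end{document}
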